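\documentclass[11pt]{amsproc}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\girth}{girth}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\ph{\varphi}
\def\hX{\widehat X}

\title[Shortest elements in the derived series]{The exact growth rate of the shortest non-trivial element in the derived series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the shortest non-trivial element in the $n$-th derived subgroup of a non-abelian free group has length $(1+\sqrt5)^n$, up to a factor between $1$ and the golden ratio. This determines an exponent introduced by Elkasapy and Thom.
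\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a theorem of Levi \cite{levi}, the derived series of a free group has trivial intersection, and the same is true of the lower central series. Fox \cite{fox}, Malestein--Putman \cite{mp} and Elkasapy--Thom \cite{et} studied how fast short words disappear from these series. For the derived series, this asks for the length of the shortest law of all $n$-step solvable groups. Elkasapy and Thom placed its exponential growth rate between $3$ and $(3+\sqrt{17})/2=3.56\ldots$.

In this note we prove that the rate is $1+\sqrt5=3.236\ldots$, and we find the length itself up to a bounded factor. The main work is the sharp lower bound.

\vspace{0.2cm}

Graphs may have multiple edges, and each edge has a non-negative length. For a finite subgraph $Y$, we write $|Y|$ for its total length and call its first Betti number its \emph{rank}. An \emph{arc} of $Y$ is an edge of the graph obtained by suppressing the vertices of degree two. Names such as theta graph, $K_4$, prism or triangle refer to this suppressed graph. A \emph{circuit} is an embedded circle, and the \emph{girth} is the least length of a circuit. Throughout,
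$$\ph=\frac{1+\sqrt5}2,\qquad \lambda=2\ph,\qquad \kappa=\lambda-3=\ph^{-3},\qquad r=2-\ph=\ph^{-2}.$$
Note that $\lambda\kappa=1-\kappa$.

\section{Growth of girth in the derived series}\label{girth}

Let $\ell$ be the word length on the free group $\F_2$. Denote by $\beta(n)$ the least length of a non-trivial element of the derived subgroup $\F_2^{(n)}$, and by $\alpha(n)$ the same quantity for the term $\gamma_n(\F_2)$ of the lower central series. As in \cite{et}, put
$$\alpha=\lim_{n\to\infty}\frac{\log_2\alpha(n)}{\log_2 n},\qquad \beta=\lim_{n\to\infty}\frac{\log_2\beta(n)}{n}.$$
The main theorem of \cite{et} states that $\alpha\le1.4411\ldots$ and
$$1.5849\ldots=\log_23\le\beta\le\log_2(3+\sqrt{17})-1=1.8325\ldots.$$
For the lower central series, Elkasapy \cite{elk} later proved $\alpha\le\log_\ph2$, and Keren \cite{keren} proved $\alpha(n)\ge2n$ for $n\ge2$. The lower bound on $\beta$ comes from the fact that passing to the commutator subgroup at least triples the girth. Other proofs of this fact are given in \cite{fis,gsu}. We prove the following.

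\begin{theorem}\label{main}
For all $n\ge0$,
$$(1+\sqrt5)^n\le\beta(n)\le\frac{1+\sqrt5}{2}\cdot(1+\sqrt5)^n.$$
In particular, $\beta=\log_2(1+\sqrt5)=1.6942\ldots$.
\end{theorem}

This settles the derived series. We obtain no new bound on $\alpha$.

We use the standard description of free solvable groups by homology of graphs, see \cite{dls,mruv}. For a connected graph $X$, let $\pi\colon\hX\to X$ be its maximal abelian cover, with the lifted edge lengths. Let $X_0$ be the theta graph with edges of lengths $0,1,1$, and let $X_{n+1}=\widehat{X_n}$. These graphs are cubic. Collapsing the edges of length zero in $X_n$ gives the Cayley graph of $\F_2/\F_2^{(n)}$, so $\beta(n)$ is the girth of $X_n$.

Friedman, Izsak and Silberman \cite{fis} showed that the girth of $\hX$ is determined by the subgraphs of $X$ of rank two. To iterate such a statement, one must control subgraphs of rank two in $\hX$, and these depend on subgraphs of higher rank in $X$. We show that the process can be stopped at rank four without loss in the growth rate. The upper bound in Theorem \ref{main} is Proposition \ref{upper}, and the lower bound is Corollary \ref{lower}.

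\section{The construction}

The recursion in \cite{et} works with subgroups of rank two. We use rank three.

\begin{lemma}\label{cage}
Suppose that $X$ contains a $K_4$ of length $T$ with two opposite arcs of total length $A$. Then $\hX$ contains a $K_4$ of length $3T+A$ with two opposite arcs of total length $T-A$.
\end{lemma}
\begin{proof}
Call the given graph $K$, and number its branch vertices so that the two arcs are $l=12$ and $l'=34$. Let $P=\{13,14,23,24\}$ be the set of the other arcs. Since $H_1(K)$ injects into $H_1(X)$, a component of $\pi^{-1}K$ is the maximal abelian cover of $K$. In this component, the lifts $l_u$ of $l$ can be indexed by the vectors $u\in\Z^P$ with coordinate sum $1$, and the lifts $l'_u$ of $l'$ by those with sum $2$, so that a lift of $q\in P$ joins $l_u$ to $l'_{u+q}$.

Take the twelve lifts joining $l_p$ to $l'_{p+q}$ for distinct $p,q\in P$. Add the four arcs $l_p$, and the four arcs $l'_{p+q}$ for which $p$ and $q$ meet different ends of $l'$. The total length is $3(T-A)+4A$. Each $l_p$ meets two of the twelve lifts at one end and one at the other. So we obtain a $K_4$ with one branch vertex $z_p$ on each $l_p$, lying over the end of $l$ that is not on $p$. The arc from $z_{13}$ to $z_{23}$ consists of a lift of $23$ and a lift of $13$. The opposite arc consists of a lift of $24$ and a lift of $14$.
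\end{proof}

If $l$ and $l'$ are collapsed, this subgraph is the familiar adamantane cage in the diamond lattice.

\begin{proposition}\label{upper}
We have $\beta(n)\le\ph\lambda^n$ for all $n\ge0$.
\end{proposition}
\begin{proof}
The case $n=0$ is clear. The graph $X_1$ is the hexagonal lattice, and three hexagons around a vertex form a $K_4$ with $(T,A)=(10,2)$. Here $T+\kappa A=\lambda^2$. The substitution $(T,A)\mapsto(3T+A,T-A)$ multiplies $T+\kappa A$ by $\lambda$. Hence $X_n$ contains a $K_4$ of length at most $\lambda^{n+1}$, and one of its four triangles has at most half that length.
\end{proof}

\section{Lower bounds for the derived series}

\subsection{Admissible graphs}

Let $X$ be a connected cubic graph, and let $C=H_1(X;\Z/2)$ be its cycle space. Its elements are the finite disjoint unions of circuits. For a finite-dimensional subspace $V\subset C$, let $\supp V$ be the union of its elements, and put $|V|=|\supp V|$. Every edge $e$ defines a linear functional on $C$, and $e\in\supp V$ if and only if $e|_V\ne0$. Linear inequalities between the numbers $|V|$ can therefore be checked one functional at a time. For example,
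\begin{equation}\label{submod}
|V|+|V'|\ge|\langle V,V'\rangle|+|V\cap V'|.
\end{equation}
The minima of $|V|$ in each dimension are a weighted form of Wei's generalized Hamming weights \cite{wei}. Subspaces of dimension $1$, $2$ and $3$ will be called \emph{points}, \emph{lines} and \emph{planes}.

Besides $\ph\approx1.618034$, $\kappa\approx0.236068$ and $r\approx0.381966$, we need the constants
\begin{gather*}
g_1=1,\quad g_2=\ph,\quad g_3=\ph+\tfrac12,\quad g_4=\tfrac\ph2+\tfrac{11}6\approx2.642350,\quad g_5=g_4+\tfrac14,\\
f=\ph+\tfrac23\approx2.284701,\qquad t=\tfrac56\ph^2\approx2.181695,\\
y=\ph g_4\approx4.275413,\qquad \nu=\frac{f+2\kappa}{1+\kappa}\approx2.230328.
\end{gather*}
We call $X$ \emph{admissible} if the following hold for all subspaces $W\subset C$, all lines $U\subset W$, and all non-zero $v\in W$ and $a\in U$:
\begin{align}
|W|&\ge g_d&&\text{if }1\le d=\dim W\le4,\tag{A1}\\
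|W|+\kappa(|W|-|v|)&\ge f&&\text{if }\dim W=3,\tag{A2}\\
|W|+|U|/\ph&\ge t+1&&\text{if }\dim W=3,\tag{A3}\\
|W|+|U|&\ge y&&\text{if }\dim W=4,\tag{A4}\\
|W|+|a|+\kappa(|W|-|U|)&\ge\ph f&&\text{if }\dim W=4.\tag{A5}
\end{align}
Condition (A2) bounds the quantity $T+\kappa A$ of the previous section. The other conditions are chosen so that the following theorem holds.

\begin{theorem}\label{step}
If $X$ is admissible, then so is the graph $\lambda^{-1}\hX$ obtained from $\hX$ by dividing all lengths by $\lambda$.
\end{theorem}

\begin{corollary}\label{lower}
We have $\beta(n)\ge\lambda^n$ for all $n\ge0$.
\end{corollary}
\begin{proof}
The graph $X_0$ is admissible. Hence so is $\lambda^{-n}X_n$, and its girth is at least $g_1=1$.
\end{proof}

The rest of this section proves Theorem \ref{step}.

\begin{lemma}\label{conseq}
\begin{enumerate}
\item[(a)] Condition {\rm(A1)} implies that subgraphs of rank at least $5$ have length at least $g_5$.
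\item[(b)] Assume {\rm(A1)} for $d\le2$, and {\rm(A2)} for cycle spaces of subgraphs of rank $3$. Let $Z$ be a connected subgraph of rank $3$ without leaves. Then $|Z|+r|l|\ge\nu$ for each arc $l$ of $Z$, and $|Z|\ge\nu$ unless $Z$ is a $K_4$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Pass to a subgraph of rank $5$ without leaves. It has at most eight branch vertices, so it has a circuit made of at most four arcs. One of them has length at least $1/4$, and deleting it leaves rank $4$.

(b) If $Z$ has a bridge, then $|Z|\ge g_1+g_2>\nu$. If $Z$ consists of two bigons joined by two arcs, apply (A2) to the union $v$ of the bigons, which has $|v|\ge2$. Otherwise $Z$ is a $K_4$. Let $v$ be the quadrilateral avoiding $l$. The two triangles through $l$ give $|v|+2|l|\ge2$. So (A2) yields $(1+\kappa)|Z|+2\kappa|l|\ge f+2\kappa$, and $2\kappa/(1+\kappa)=r$.
\end{proof}

From now on, $X$ is admissible.

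\subsection{Configurations of lines}

A line $\langle a,b\rangle$ is determined by its \emph{form} $a\wedge b\in\Lambda^2C$. If two lines are skew, the sum of their forms has rank $4$. If two distinct lines meet in a point $c$ and span the plane $\Pi$, the sum is the form of the third line through $c$ in $\Pi$. Three such lines are a \emph{pencil} with \emph{centre} $c$, and they satisfy
\begin{equation}\label{pencil}
|U_1|+|U_2|+|U_3|=2|\Pi|+|c|\ge2\ph^2.
\end{equation}
For a plane $\Pi$, sending a non-zero functional to the form of its kernel defines a linear isomorphism $\Pi^*\to\Lambda^2\Pi$.

\begin{lemma}\label{four}
Let $U_1,\dots,U_4$ be distinct lines whose forms have sum zero. Let $S$ be their span, and let $n(e)$ be the number of lines on which $e\in\supp S$ is non-zero. After renumbering, one of the following holds.
\begin{enumerate}
\item[(a)] The lines are pairwise skew, and $n(e)\ge3$.
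\item[(b)] $S$ is a plane, $U_i=\ker p_i$ with $\sum p_i=0$, and the $p_i$ are exactly the functionals that are non-zero at a certain $v_0\in S$. With $T=|S|$ and $A=|S|-|v_0|$, we have $\sum|U_i|=3T+A$ and $T+\kappa A\ge f$.
\item[(c)] $\dim S=4$, the intersections $a=U_1\cap U_2$ and $b=U_3\cap U_4$ are points, and $n(e)\ge2+e(a)+e(b)$, with values read in $\{0,1\}\subset\Z$.
\end{enumerate}
In cases {\rm(a)} and {\rm(c)}, $\sum|U_i|\ge2|S|+2$.
\end{lemma}
\begin{proof}
If $e|_{U_i}\neq0$, contracting the form of $U_i$ with $e$ gives a point of $U_i$. These points have sum zero. So $n(e)\ge2$, and equality forces two lines to meet. This gives (a) for pairwise skew lines.

Suppose that $U_1$ and $U_2$ meet in $a$, and let $L$ be the third line of their pencil. Then $U_3,U_4,L$ is a pencil too. If the planes of the two pencils agree, any three $p_i$ are independent, and (b) follows using (A2). Otherwise we get (c), because $e(a)=1$ implies that $e$ is non-zero on $L$, and hence on $U_3$ or $U_4$.
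\end{proof}

\subsection{The area of a cycle}

We use the classical signed area, which is the quadratic term of the Magnus expansion. Orient the edges of $X$ and fix a base vertex in $\hX$. For a point $x$ of $\hX$, let $\chi(x)$ be the real $1$-chain in $X$ obtained by projecting any path from the base vertex to $x$. For an edge $\epsilon$ of $\hX$, let $\chi(\epsilon)$ be the value at its midpoint. To an integral cycle $w=\sum n_\epsilon\epsilon$ in $\hX$ assign the matrix
$$\sum_\epsilon n_\epsilon\,\chi(\epsilon)\otimes\pi\epsilon .$$
It is antisymmetric, because $\chi(\epsilon)\otimes\pi\epsilon+\pi\epsilon\otimes\chi(\epsilon)$ is the increment of $\chi\otimes\chi$ along $\epsilon$. Its column at $e$ is $\sum_{\pi\epsilon=e}n_\epsilon\chi(\epsilon)$. This is an integral cycle, since $\sum_{\pi\epsilon=e}n_\epsilon=0$. Reduction modulo $2$ thus gives a linear map
$$\omega\colon H_1(\hX;\Z/2)\to\Lambda^2C.$$
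Let $S(w)\subset C$ be the column space of $\omega(w)$, and put $h(w)=|w|/2$. The dimension of $S(w)$ is even. An edge $e$ lies in $\supp S(w)$ exactly when the column at $e$ is non-zero. A cycle contains an even number of lifts of each edge, so its image subgraph $\pi w$ satisfies
$$\supp S(w)\subset\pi w,\qquad h(w)\ge|\pi w|\ge|S(w)|.$$

\begin{lemma}\label{circuit}
Let $w$ and $w'$ be circuits in $\hX$.
\begin{enumerate}
\item[(a)] The rank of $\pi w$ is at least $2$, so $h(w)\ge\ph$. If $\omega(w)=0$, then $h(w)\ge|\pi w|+1$. If $S(w)$ is not a line, then $h(w)\ge\ph^2$.
\item[(b)] If $\pi w$ has rank at least $3$, then $h(w)\ge\nu$.
\item[(c)] If $\omega(w)=\omega(w')\ne0$ and $\pi(w\cup w')$ has rank at least $3$, then $h(w)+h(w')\ge|S(w)|+\nu$ and $\max\{h(w),h(w')\}>2.1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The projection of $w$ is a null-homologous closed walk without backtracking, so its image has rank at least $2$. Suppose that $\omega(w)=0$. If every edge of $\pi w$ is used at least four times, the claim is clear. Otherwise some edge has exactly two lifts $\epsilon\ne\epsilon'$ in $w$. Then $\chi(\epsilon)-\chi(\epsilon')$ is a non-zero integral cycle divisible by $2$. Both paths from $\epsilon$ to $\epsilon'$ in $w$ pass at least twice over each edge of this cycle, so $h(w)\ge|\pi w|+1$. The last claim follows since $g_4>\ph+1=\ph^2$.

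(b) As $g_4>\nu$, we may assume that the rank is $3$. Suppose that every edge of $\pi w$ is used exactly twice. Then each turn at a branch vertex is used once, and attaching a disc along the walk gives a closed orientable surface of Euler characteristic $-1$. This is impossible. So some arc is used at least four times, and Lemma \ref{conseq}(b) applies.

(c) By (b), we may assume that both images have rank $2$. They are distinct and have the same cycle space $S(w)$. So they consist of the same two disjoint circuits, joined by different paths. Their union is not a $K_4$ and has length at least $\nu$. Hence $h(w)+h(w')\ge|S(w)|+\nu\ge2+\nu>4.2$.
\end{proof}

\begin{lemma}\label{ear}
Let $Y_0\subset\hX$ be connected, and let $P$ be a path with both ends in $Y_0$ such that $\pi P\not\subset\pi Y_0$. Put $z=|\pi P\setminus\pi Y_0|$. Then $|P|\ge\min\{1+2z,\ph+z\}$.
\end{lemma}
\begin{proof}
Closing up $P$ in $Y_0$ shows that the projection of $P$ traverses each edge of $\pi P\setminus\pi Y_0$ in both directions. If $\pi P$ has rank at least $2$, then $|P|\ge|\pi P|+z\ge\ph+z$. Otherwise $\pi P$ has exactly one circuit. A walk without backtracking traverses it in only one direction, so it lies in $\pi Y_0$, and $|P|\ge1+2z$.
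\end{proof}

From now on $Y$ is a finite, connected, bridgeless subgraph of $\hX$. We write $m(e)$ for the number of lifts of $e$ in $Y$, so that $|Y|=\sum_em(e)|e|$. These lifts meet each cycle of $Y$ an even number of times, so they form a cut. In particular, $m(e)\ne1$.

\begin{lemma}\label{flat}
Suppose that $Y$ contains a theta graph $\theta$ whose image $\Theta$ has rank $2$. If $Y$ has rank $3$, then $|Y|\ge3\ph^2$. If $Y$ has rank $4$, then $|Y|\ge3\ph^2+1$.
\end{lemma}
\begin{proof}
On the cycles lying over $\Theta$, the map $\omega$ has rank at most $1$. So a circuit of $\theta$ lies in its kernel, and Lemma \ref{circuit}(a) gives $|\theta|\ge3|\Theta|+1$. Every non-zero cycle in the kernel has $h\ge\ph^2$, and
$$|V|=2^{2-\dim V}\sum_{w\in V}h(w)$$
for any space $V$ of cycles. Hence a subgraph over $\Theta$ has length at least $3\ph^2$ if its rank is $3$, and at least $\frac72\ph^2>3\ph^2+1$ if its rank is $4$.

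An \emph{ear} is a path in $Y$ meeting $\theta$ exactly in its ends. If an ear $P$ does not lie over $\Theta$, apply Lemma \ref{ear} with $|\Theta|\ge\ph$ and $|\Theta|+z\ge\ph+\frac12$. This gives
\begin{equation}\label{ears}
|\theta|+s|P|\ge3\ph+1+2s\qquad\text{for }s\in\{1,\tfrac32\}.
\end{equation}
Thus $|\theta\cup P|\ge3\ph^2$ for every ear, which settles rank $3$.

In rank $4$ we may assume that $\pi Y\ne\Theta$. If some circuit of $Y$ is disjoint from $\theta$, then $|Y|\ge5\ph+1>3\ph^2+1$. Otherwise $Y$ is obtained from $\theta$ by adding two disjoint ears or a tripod. In the first case, one ear does not lie over $\Theta$ and has length at least $1$. If an ear in the tripod lies over $\Theta$, the remaining leg has length at least $1$ by Lemma \ref{ear}. If none does, average \eqref{ears} with $s=\frac32$ over the three ears.
\end{proof}

If $Y$ is planar with face boundaries $F_i$, we write $\omega_i=\omega(F_i)$ and $U_i=S(F_i)$. Each edge lies on two faces, so
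\begin{equation}\label{faces}
|Y|=\sum_ih(F_i),\qquad\sum_i\omega_i=0,\qquad m(e)\ge n(e):=\#\{i: e|_{U_i}\ne0\}.
\end{equation}

\subsection{Subgraphs of rank at most three}

\begin{proposition}\label{three}
If $Y$ has rank at most $3$, its cycle space satisfies {\rm(A1)--(A3)} in $\lambda^{-1}\hX$.
\end{proposition}
\begin{proof}
A circuit has length at least $2\ph=\lambda$. The length of a theta graph is the sum of $h$ over its three circuits. This is at least $2\ph^2=\lambda g_2$, by \eqref{pencil} if all three spaces $S(w)$ are lines, and by Lemma \ref{circuit}(a) otherwise.

In rank $3$, the graph $Y$ is planar with four faces. Conditions (A1) and (A3) hold if $|Y|\ge\lambda t=7.06\ldots$, and all three hold if $|Y|\ge\lambda f=7.39\ldots$. If some $U_i$ is not a line, then $|Y|\ge4\ph+1>7.47$. So assume that all are lines.

Suppose that $\omega_1=\omega_2$, and hence $\omega_3=\omega_4$. By Lemma \ref{circuit}(c), either $|Y|\ge2(\ph+\nu)>7.69$, or one of the two pairs, say $F_1,F_2$, has a common image $\Theta$ of rank $2$. If $F_1$ meets $F_2$, or if $\pi Y=\Theta$, then Lemma \ref{flat} gives $|Y|>7.85$. Otherwise $m\ge4$ on $\Theta$, and $|Y|\ge2|\pi Y|+2|\Theta|\ge4\ph+1$.

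We may now apply Lemma \ref{four}, and $\omega$ is injective on the cycles of $Y$. Fix a non-zero cycle $v$ of $Y$ and write
$$\Phi:=|Y|+\kappa(|Y|-|v|)=\sum_e\mu(e)|e|,$$
where a lift of $e$ contributes $1$ to $\mu(e)$ if it lies in $v$, and $1+\kappa$ otherwise. Since $v$ contains an even number of lifts, $m(e)\ge3$ implies $\mu(e)\ge3+\kappa$.

In case (a), $|Y|\ge3g_4>7.92$.

In case (b), $|Y|\ge3T+A\ge3f=\lambda g_3$, and
$$\Phi\ge(3+\kappa)(T-A)+4A=\lambda(T+\kappa A)\ge\lambda f.$$
A line $U$ of cycles of $Y$ is mapped by $\omega$ to a pencil in $S$, so $|U|\ge2T+1$. As $3+2/\ph=1/\kappa$, we obtain $|Y|+|U|/\ph\ge f/\kappa+1/\ph=\lambda(t+1)$.

In case (c), $|Y|\ge2g_4+2>\lambda t$, so only (A2) remains. If $a\ne b$, then
$$\Phi\ge2|S|+|a|+|b|+\kappa|a+b|>7.52.$$
If $a=b$, then $S(v)$ is a line through $a$. Consider $e\in\supp S\setminus\supp S(v)$ with $m(e)=2$. A cycle $w$ of $Y$ contains both lifts $\epsilon,\epsilon'$ or neither, and the column of $\omega(w)$ at $e$ is accordingly $\chi(\epsilon)-\chi(\epsilon')$ or zero. This column is non-zero for some $w$ and zero for $v$. So $v$ avoids both lifts, and $\mu(e)=2+2\kappa$. By (A5),
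$$\Phi\ge2|S|+2|a|+2\kappa(|S|-|S(v)|)\ge2\ph f=\lambda f.\qedhere$$
\end{proof}

\subsection{Subgraphs of rank four}

Let $Y$ have rank $4$. Then $Y$ is planar or is a $K_{3,3}$. For a line $U$ of cycles of $Y$ and a non-zero $a\in U$, put
$$N=Y\setminus\supp U,\qquad\Psi=|Y|+|a|+\kappa|N|.$$
We must prove
\begin{equation}\label{goal}
|Y|\ge\lambda g_4=2y,\quad|Y|+|U|\ge\lambda y=13.8355\ldots,\quad\Psi\ge\lambda\ph f=11.9628\ldots.
\end{equation}
Set
$$\sigma=\lambda(y-\ph)=2t+2\ph+1=8.5994\ldots,\qquad\tau=\lambda(\ph f-1)=8.7267\ldots.$$
By Proposition \ref{three}, the first two inequalities hold if $|Y|\ge\sigma$, and the third holds if $|Y|+\kappa|N|\ge\tau$. We call $Y$ \emph{long} if $|Y|\ge\tau$. A long graph satisfies \eqref{goal}. The three arcs of a prism that join its two triangles are called \emph{rungs}.

\begin{lemma}\label{reduce}
Let $Y$ be a prism or a $K_{3,3}$ with $|Y|\ge\lambda g_4$, and suppose that $\Psi<\lambda\ph f$. Then $a$ is a triangle or a quadrilateral, and every branch vertex off $a$ is an end of an arc in $N$. If $a$ is a quadrilateral, then $N$ contains the arc disjoint from $a$. If $Y$ is a prism, then $N$ contains a rung.
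\end{lemma}
\begin{proof}
In this proof we divide all lengths by $\lambda$, so that $\Psi<\ph f<3.697$. Since $g_4+2>\ph f$, the cycle $a$ is a circuit. If it has at least five arcs, it has a chord $s$, and
$$|Y|+|a|=|a\cup s|+|Y\setminus s|\ge g_2+g_3>3.73.$$
So $a$ has three or four arcs. Write $U=\langle a,b\rangle$. Then $\supp U=a\cup b$, which gives the claim about branch vertices. If $a$ is a triangle, then $N$ contains a rung, because $b$ cannot contain all three.

Let $a$ be a quadrilateral and $l$ the arc disjoint from it. In a prism, $l$ is a rung. Suppose that $l\not\subset N$. Then $N$ contains arcs $s,s'$ joining the two ends of $l$ to $a$. Say $|s|\le|s'|$, and put $d=|s|+|s'|$. If $d\ge\frac14$, then $\Psi\ge g_4+1+\kappa/4>3.70$. Otherwise, let $s''$ be the third arc at the common end of $l$ and $s$. By Proposition \ref{three}, Lemma \ref{conseq}(b) applies to $Y\setminus s''$ and its arc $s'$. Thus
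$$|Y|+|a|=|a\cup s\cup s''|+|Y\setminus s''|-|s|\ge\ph+\nu-r|s'|-|s|,$$
and $\Psi\ge\ph+\nu-(\frac{1+r}2-\kappa)d>3.73$. Both cases are contradictions.
\end{proof}

\begin{lemma}\label{long}
Let $S\subset C$ have dimension $4$. Each of the following implies that $Y$ is long.
\begin{enumerate}
\item[(a)] We have $m\ge3$ on $\supp S$, and the edges of $\supp S$ with $m=3$ induce at most three functionals on $S$.
\item[(b)] We have $|Y|\ge T+A+2|S|+1$ and $|Y|\ge2T+|S|+|L|$ for some line $L\subset S$ and some numbers $T,A$ with $T+\kappa A\ge f$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), $|Y|\ge|S|+\sum_{i=1}^3|\ker p_i|\ge g_4+3g_3>8.99$ for suitable distinct functionals $p_i$. In (b), averaging with weights $r$ and $1/\ph$ gives
$$|Y|\ge\ph(T+\kappa A)+\frac{|S|+|L|}\ph+2r|S|+r\ge\ph f+\frac y\ph+2rg_4+r>8.739.\qedhere$$
\end{proof}

\subsection{The planar case}

\begin{proposition}\label{planar}
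Every planar $Y$ of rank $4$ satisfies \eqref{goal}.
\end{proposition}
\begin{proof}
Assume that $Y$ is not long. Since $5\ph+1>\tau$, all five $U_i$ are lines. Let $S$ be their span. We use two observations.

First, if $m(e)=n(e)\in\{2,3\}$, then counting incidences shows that the lifts of $e$ lie only on the faces counted by $n(e)$, and that any two of these faces share a lift. We call such an edge \emph{tight}.

Second, suppose that $F_i$ is a bigon. Its two neighbours $F_j,F_k$ are distinct. \emph{Flipping} the bigon gives an embedding in which they are replaced by $F_j+F_i$ and $F_k+F_i$, and \eqref{faces} applies to this embedding too.

\medskip\noindent\emph{Case 1: two lines coincide.}
Say $U_1=U_2$. Then $U_3,U_4,U_5$ is a pencil, with plane $\Pi$ and centre $c$. By \eqref{pencil}, $h(F_1)+h(F_2)<\tau-2\ph^2<\ph+\nu$. So $\pi(F_1\cup F_2)$ has rank $2$ by Lemma \ref{circuit}(c), and $F_1,F_2$ are disjoint by Lemma \ref{flat}. In particular, $Y=F_3\cup F_4\cup F_5$.

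If $U_1\not\subset\Pi$, then $\pi Y$ has rank at least $4$, and
$$|Y|\ge2\ph+2|\Pi|+|c|+(|\pi Y|-|\Pi|)\ge2\ph+g_3+1+g_4>\tau.$$
If $U_1$ belongs to the pencil, the argument above gives three disjoint faces, and $|Y|\ge6\ph>\tau$. So $U_1\subset\Pi$ and $c\notin U_1$.

Suppose that $F_1$ is a bigon, with neighbours $F_3,F_4$. Flipping it shows that $m\ge5$ on $\supp\Pi$, apart from the edges vanishing on $U_1$, where $m\ge3$, and those vanishing on $U_5$, where $m\ge4$. Hence $|Y|\ge3|\Pi|+|U_1|+|U_1\cap U_5|>8.97$. The same applies to $F_2$. So both are triangles, and $Y$ is a prism. By (A1) and (A3),
$$|Y|\ge2|\Pi|+2|U_1|+1\ge2t+2\ph+1=\sigma.$$
For the last inequality of \eqref{goal}, Lemma \ref{reduce} lets us assume that $a$ is a face and that $N$ contains a rung. An edge of $\supp\Pi\setminus\supp U_1$ has $m\ge4$, or is tight with one lift on each rung. Using (A3) again, we get
$$\Psi\ge(2+\kappa)|\Pi|+(2-\kappa)|U_1|+2|S(a)|+1\ge(2+\kappa)t+(4-\kappa)\ph+1>11.968.$$

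\medskip
In the remaining cases the lines are distinct. Then any four $\omega_i$ are linearly independent, and $\dim S\ge4$.

\medskip\noindent\emph{Case 2: $\dim S\ge5$.}
If the lines are pairwise skew, then $n\ge3$ on $\supp S$, as in Lemma \ref{four}. Therefore
$$|Y|\ge\tfrac13\sum_{i<j}|\langle U_i,U_j\rangle|\ge\tfrac{10}3g_4>8.80.$$
Otherwise let $U_4,U_5,L$ be a pencil, with plane $\Pi'$ and centre $c$. By \eqref{pencil},
\begin{equation}\label{merge}
\sum_{i=1}^5|U_i|=|U_1|+|U_2|+|U_3|+|L|+|c|+2(|\Pi'|-|L|).
\end{equation}
Lemma \ref{four} applies to $U_1,U_2,U_3,L$, whose span $S'$ has dimension at least $4$. By \eqref{submod}, $|\Pi'|-|L|\ge|S|-|S'|$. Hence $|Y|\ge2|S|+3\ge2g_5+3>8.78$.

\medskip\noindent\emph{Case 3: $\dim S=4$ and no three lines are coplanar.}
Here $n\ge3$ on $\supp S$, with equality only for functionals vanishing on two lines. By Lemma \ref{long}(a), at least four pairs of lines meet. The Pfaffian is a quadratic form on $\Lambda^2S$ that vanishes on each $\omega_i$, and its polar form is non-zero exactly on the skew pairs. Since $\sum\omega_i=0$, the intersection graph of the five lines has even degrees and an even number of edges. So it is a $4$-cycle with an isolated vertex, or it contains two triangles with exactly one common vertex.

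In the second case, say $U_1,U_2,U_3$ pass through a point $c$, and $U_3,U_4,U_5$ through a point $c'$. If $c=c'$, all $\omega_i$ lie in the $3$-dimensional space $c\wedge S$. If $c\ne c'$, then $\omega_1+\omega_2$ lies in $(c\wedge S)\cap(c'\wedge S)=\{0,\omega_3\}$. Both contradict independence.

So $S$ has a basis $(x_i)_{i\in\Z/4}$ with $\omega_i=x_i\wedge x_{i+1}$ for $i\le4$ and $\omega_5=(x_1+x_3)\wedge(x_2+x_4)$. Let $W_i$ be the span and $v_i$ the sum of the three basis vectors other than $x_i$. We claim that
$$(1+3\kappa)|Y|\ge\sum_{i=1}^4\bigl((1+\kappa)|W_i|-\kappa|v_i|+\kappa|x_i|\bigr)+8\kappa|S|.$$
Indeed, an edge that is non-zero on $1,2,3,4$ basis vectors has $n=3,4,5,4$, respectively. Its coefficient on the right is $3+9\kappa$, $4+12\kappa$, $4+14\kappa$, $4+12\kappa$. By (A1) and (A2), $|Y|\ge(4f+4\kappa+8\kappa g_4)/(1+3\kappa)>8.82$.

\medskip\noindent\emph{Case 4: $\dim S=4$ and $U_1,U_2,U_3$ lie in a plane $\Pi$.}
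Then $\omega_4+\omega_5$ is the form of a line $L\subset\Pi$. Let $\Pi'$ and $c$ be the plane and centre of the pencil $U_4,U_5,L$. Apply Lemma \ref{four}(b) to $U_1,U_2,U_3,L$, obtaining $p_1,\dots,p_4$, $T$ and $A$. The $p_i$ identify $\Pi$ with the vectors of even weight in $(\Z/2)^4$, and we may assume that $c=(1,1,0,0)$.

The \emph{pattern} of $e\in\supp S$ is the set of $i$ with $e|_{U_i}\ne0$. The table lists all possibilities. Its last two columns will be used at the end of the proof.
$$\begin{array}{c|c|c|c}
e|_\Pi&\text{pattern}&\text{left}&\text{right}\\\hline
0&45&2&2\\
p_1&2345&4&4\\
p_2&1345&6&6\\
p_3&124&5&5\\
p_3&125&5+\kappa&5+\kappa\\
p_4&123&5&5\\
p_4&12345&7&5+r+\kappa\\
p_1+p_2&1234\text{ or }1235&6&6-\kappa\text{ or }6\\
p_1+p_3&12345&7&6\\
p_2+p_3&12345&7&6+r
\end{array}$$
Let $x_J$ be the total length of the edges with pattern $J$. Put $E=|\Pi'|-|L|$, so that $E\ge x_{45}=|S|-T$. By \eqref{merge},
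\begin{equation}\label{sig}
|Y|\ge\Sigma:=\sum_i|U_i|=3T+A+|c|+2E\ge T+A+2|S|+1.
\end{equation}
The table also gives
\begin{equation}\label{pat}
\begin{aligned}
x_{12j}&\ge|U_j|-|c|-A-E\qquad(j=4,5),\\
x_{124}+x_{125}&\ge|\Pi'|-|c|-A-E,\\
x_{123}&\ge|U_3|-|c|-A-E+x_{45}.
\end{aligned}
\end{equation}

We claim that each of the patterns $45,123,124,125$ occurs at a tight edge. If $J$ does not, then $|Y|\ge\Sigma+x_J$. For $J=45$ this is at least $3|S|+1>\tau$. For $J=123$ it is at least $T+2|S|+|U_3|>9$. For $J=12j$ with $j\in\{4,5\}$ it is at least $2T+|S|+|U_j|$, and Lemma \ref{long}(b) applies. This proves the claim.

Hence the pairs $12,13,23,14,24,15,25,45$ of faces are adjacent, and only $F_3$ can be a bigon. If it is one, flipping it shows that $m\ge5$ on $c$, and $|Y|\ge2|S|+T+2|c|>9$. So $Y$ is a prism. Exchanging $4$ and $5$ if necessary, we may assume that its triangles are $F_3$ and $F_4$.

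Applying \eqref{pencil} to $L$, $U_3$ and $\ker(p_1+p_2)$ gives $|c|\ge|L|+|U_3|-T-A$. Therefore
$$\Sigma\ge T+|S|+|U_3|+|\Pi'|\ge T+y+g_3.$$
Averaging this with \eqref{sig}, we obtain
$$|Y|\ge f+\kappa(2g_4+1)+(1-\kappa)(y+g_3)>8.65>\sigma.$$

It remains to bound $\Psi$, and we may assume the conclusions of Lemma \ref{reduce}. A tight edge with pattern $125$ has a lift on each rung. So every edge with this pattern has coefficient at least $3+\kappa$ in $|Y|+\kappa|N|$. For $j=3,4$, a tight edge with pattern $12j$ has a lift on each arc at the vertex $F_1\cap F_2\cap F_j$. So the same bound holds for the pattern $12j$ whenever this vertex is off $a$.

If $a$ is $F_3$ or $F_5$, then \eqref{sig} and \eqref{pat} give
\begin{align*}
|Y|+\kappa|N|&\ge\Sigma+\kappa(x_{124}+x_{125})\\
&\ge(1+\kappa)T+(1-\kappa)(A+|c|)+(2-\kappa)|S|+\kappa|\Pi'|\\
&\ge(1+\kappa)f+1-\kappa+(2-\kappa)g_4+\kappa g_3>8.748>\tau.
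\end{align*}
If $a=F_4$, then
\begin{align*}
|Y|+\kappa|N|&\ge\Sigma+\kappa(x_{123}+x_{125})\\
&\ge(1+\kappa)T+(1-2\kappa)(A+|c|)+(2-\kappa)|S|+\kappa(|U_3|+|U_5|)\\
&\ge(1+\kappa)f+1-2\kappa+(2-\kappa)g_4+2\kappa\ph>8.776>\tau.
\end{align*}
By symmetry, only $a=F_1$ remains. Then $\Psi\ge\Sigma+\kappa x_{125}+2|U_1|$. With $c'=(0,1,0,1)\in\Pi$, we have
\begin{align*}
\Sigma+\kappa x_{125}+2|U_1|\ge{}&r\bigl(|\Pi'|+|U_5|/\ph+|c|+|c'|\bigr)+\ph(T+\kappa A)\\
&+(1+r)(|S|+|U_1|)+\kappa|U_1|,
\end{align*}
because the coefficients of an edge on the two sides are the last two columns of the table. By (A1)--(A4),
$$\Psi\ge r(t+3)+\ph f+(1+r)y+\kappa\ph=9+\tfrac{11}6\ph>11.966.\qedhere$$
\end{proof}

\subsection{The non-planar case}

\begin{proposition}\label{nonplanar}
If $Y$ is a $K_{3,3}$, then it satisfies \eqref{goal}.
\end{proposition}
\begin{proof}
Assume that $Y$ is not long. Let $u_1,u_2,u_3$ and $v_1,v_2,v_3$ be the two classes of branch vertices, and let $Q_{ij}$ be the quadrilateral avoiding $u_i$ and $v_j$. Write $h_{ij},\omega_{ij},S_{ij}$ for its invariants, and let $S$ be the span of all $S_{ij}$. Each row and each column of the array $(Q_{ij})$ consists of the three circuits of a theta graph, and so has sum zero. The other six non-zero cycles of $Y$ are hexagons. Each edge lies in four quadrilaterals, so
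\begin{equation}\label{nine}
\sum_{i,j}h_{ij}=2|Y|<2\tau<17.454.
\end{equation}
As $9\ph+3>17.56$, at most two of the $S_{ij}$ are not lines. The union of any two quadrilaterals is a theta graph, and its image has rank at least $3$ by Lemma \ref{flat}.

Say that $e$ \emph{kills} a row or column if it vanishes on its three spaces $S_{ij}$. The lifts of $e$ form a cut. So if $m(e)=2$, they lie on a single arc $u_iv_j$, and $e$ kills row $i$ and column $j$. If $m(e)=3$, they lie on the three arcs at some $u_i$ or $v_j$, and $e$ kills the corresponding row or column. Hence, for $e\in\supp S$,
\begin{equation}\label{kill}
m(e)\ge4-\#\{\text{rows and columns killed by }e\}.
\end{equation}
Also, $m(e)\ge5$ if $e$ is non-zero on all nine $S_{ij}$, since then $4m(e)\ge18$.

\medskip\noindent\emph{Step 1: no $\omega_{ij}$ is zero.}
Suppose that $\omega_{11}=0$. Then $S_{12}=S_{13}$ and $S_{21}=S_{31}$, and these are lines. If $\pi Q_{11}$ has rank at least $3$, then by Lemma \ref{circuit} the first row contributes at least $g_3+1+\ph+\nu>6.96$ to \eqref{nine}. If it has rank $2$, then Lemmas \ref{circuit}(a) and \ref{ear} show that the theta graph of this row has length at least
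$$2|\pi Q_{11}|+2+\min\{1+2z,\ph+z\}\ge2g_3+3>6.96,$$
because $|\pi Q_{11}|+z\ge g_3$. Each of the other two rows contributes at least $2\ph^2>5.23$ by Proposition \ref{three}. One of them contributes at least $2\ph+2.1>5.33$ by Lemma \ref{circuit}(c). This contradicts \eqref{nine}.

\medskip
Suppose for a moment that $\omega$ is not injective on the cycles of $Y$. Then it vanishes on a hexagon, which after renumbering is $Q_{12}+Q_{21}=Q_{13}+Q_{31}=Q_{23}+Q_{32}$. So $\omega_{ij}=\omega_{ji}$, and Lemma \ref{circuit}(c) gives
\begin{equation}\label{sym}
2|Y|\ge3\nu+\sum_{i\le j}|S_{ij}|.
\end{equation}

\medskip\noindent\emph{Step 2: all $S_{ij}$ are lines.}
Suppose that one or two of them have dimension at least $4$. Some row is a pencil, so \eqref{sym} would give $2|Y|\ge3\nu+2\ph^2+2\ph+g_4>17.8$. Hence $\omega$ is injective.

Assume first that only $S_{33}$ is not a line. Let $a_1,a_2$ and $b_1,b_2$ be the centres of the first two rows and columns. If $a_i\ne b_j$ for all $i,j\le2$, then $\omega_{33}=(a_1+a_2)\wedge(b_1+b_2)$, which is impossible. So we may assume that $a_2=b_2=c$. The forms $\omega_{11},\omega_{13},\omega_{31},\omega_{33}$ have the same non-zero image in $\Lambda^2(C/c)$. Thus the first row and column lie in the plane $\Pi=\langle S_{11},c\rangle$, and $S=\langle\Pi,S_{22}\rangle$ has dimension $4$. Let $T,A$ be given by Lemma \ref{four}(b) for $S_{12},S_{13},S_{21},S_{31}$.

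Only three non-zero functionals on $S$ kill a row or column. One vanishes on $\Pi$ and kills row $1$ and column $1$. The other two vanish on $S_{22}$ and kill row $2$ and column $2$, respectively. So \eqref{kill} gives $|Y|\ge2T+|S|+|S_{22}|$. Let $l$ be the arc $u_1v_1$, and put $Z=\pi(Y\setminus l)$. If $\pi l\subset Z$, then $m\ge3$ on $\supp S$, and Lemma \ref{long}(a) applies. Otherwise we use Lemma \ref{ear}, with $|Z|+z\ge|S|$. Since $Y\setminus l$ is a $K_4$ with faces $Q_{12},Q_{13},Q_{21},Q_{31}$,
$$|Y|\ge3T+A+2(|Z|-T)+\min\{1+2z,\ph+z\}.$$
So either $|Y|\ge T+A+2|S|+1$, and Lemma \ref{long}(b) applies, or $|Y|\ge2T+A+|S|+\ph\ge2f+g_4+\ph>8.82$. In every case $Y$ is long.

Now assume that two of the $S_{ij}$ are not lines. If $\dim S=4$, at most three rows and columns can be killed, and each of them spans a plane. Then \eqref{kill} gives $|Y|\ge g_4+3g_3>\tau$. So $\dim S\ge5$. Up to symmetry, there are two positions for the pair.

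Suppose that the pair is $S_{32},S_{33}$. Let $\Pi_1,\Pi_2$ and $a_1,a_2$ be the planes and centres of the first two rows. For $j=2,3$, the space $S_{3j}$ is spanned by the skew lines $S_{1j},S_{2j}$. So the third row spans $S$, and $a_1\ne a_2$. An edge of $\supp S$ kills at most one column, and then it vanishes on $a_1$ and $a_2$. By \eqref{kill},
$$|Y|\ge|S|+|\Pi_1|+|\Pi_2|+|\langle a_1,a_2\rangle|\ge g_5+2g_3+\ph>8.746>\tau.$$

Suppose that the pair is $S_{22},S_{33}$. Let $S'$ be the span of the first row and column, so that $S=\langle S',S_{23}\rangle$. If $S'$ were a plane, then $\omega_{23}+\omega_{32}=\omega_{12}+\omega_{21}$ would be the form of a line in $S'$ meeting $S_{23}$, and $\dim S\le4$. So $\dim S'=4$. We have $S_{32}\subset S_{22}$ and $S_{23}\subset S_{33}$. Lemma \ref{four} for $S_{12},S_{13},S_{21},S_{31}$, together with (A4), gives
\begin{align*}
2|Y|&\ge(|S_{22}|+|S_{32}|)+(|S_{33}|+|S_{23}|)+(|S'|+|S_{11}|)+|S'|+2\\
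&\ge3y+g_4+2>17.468.
\end{align*}
This contradicts \eqref{nine} and completes Step 2.

\medskip
Every row and column is now a pencil. Let $a_i$ and $b_j$ be their centres.

\medskip\noindent\emph{Step 3: the case that some $a_i$ equals some $b_j$.}
Call this point $c$. The four forms outside row $i$ and column $j$ have the same image in $\Lambda^2(C/c)$. If this image is zero, all nine lines contain $c$. If not, all nine lie in one plane. Let $\rho\in\{2,3,4\}$ be the rank of $\omega$ on the cycles of $Y$. If $\rho=3$, the six lines in \eqref{sym} are distinct.

Suppose that all lines contain $c$. Then $\dim S=\rho+1$, and $m\ge5$ on $c$. If $\rho=4$, then $|Y|\ge2g_5+3>\tau$. If $\rho=3$, a non-zero functional on $S$ vanishes on at most three of the six lines, and \eqref{sym} gives $2|Y|\ge3\nu+3|S|+3|c|>17.6$. If $\rho=2$, no edge of $\supp S$ kills a row or column, and $|Y|\ge4g_3+1>\tau$.

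So $S$ is a plane and $\rho=3$. A non-zero functional on $S$ vanishes on at most one of the six lines. By \eqref{sym}, $|Y|\ge\frac52|S|+\frac32\nu>8.64>\sigma$. By Lemma \ref{reduce} we may assume that $a$ is a quadrilateral, and (A3) gives
$$\Psi\ge\tfrac52|S|+2|S(a)|+\tfrac32\nu\ge\tfrac52t+2\ph+\tfrac32\nu>12.$$

\medskip\noindent\emph{Step 4: the case that $a_i\ne b_j$ for all $i,j$.}
Then $\omega_{ij}=a_i\wedge b_j$. The lines of a pencil are distinct, so the $a_i$ are distinct, and so are the $b_j$. The row and column relations now give $\sum a_i=\sum b_j=0$. Thus the $a_i$ and the $b_j$ are the points of two skew lines $L$ and $L'$, which span $S$. An edge of $\supp S$ kills at most one row, and then it vanishes on $L'$. The same holds for columns and $L$. By \eqref{kill} and (A4),
\begin{equation}\label{hyp}
|Y|\ge2|S|+|L|+|L'|\ge2y.
\end{equation}

If $U$ contains a hexagon $w$, then $\dim S(w)=4$, and $|Y|+|U|\ge2y+g_4+2\ph>14$. Otherwise $U$ is, say, a row. The plane $\Pi$ of that row contains $L'$, and $|U|\ge2|\Pi|+1$. So
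\begin{align*}
|Y|+|U|&\ge|S|+(|S|+|L|)+\ph(|\Pi|+|L'|/\ph)+r|\Pi|+1\\
&\ge g_4+y+\ph(t+1)+rg_3+1>13.87.
\end{align*}

Finally, by Lemma \ref{reduce} we may assume that $a=Q_{11}$ and that $N$ contains the arc $u_1v_1$. Among the edges of $\supp S$ that vanish on $S_{11}$, let $x,x',x''$ be the total lengths of those vanishing on $L'$, on $L$, and on neither. Then
$$x+x'+x''=|S|-|S_{11}|,\quad x+x''\le|L|-|a_1|,\quad x'+x''\le|L'|-|b_1|.$$
Hence $x+x'\ge2|S|-2|S_{11}|-|L|-|L'|+2$. An edge counted by $x$ or $x'$ has coefficient $3$ in \eqref{hyp}. If it has $m=3$, its lifts lie on the three arcs at $u_1$ or at $v_1$, so one of them is in $N$. Therefore
\begin{align*}
\Psi&\ge2|S|+|L|+|L'|+2|S_{11}|+\kappa(x+x')\\
&\ge(2+2\kappa)|S|+(1-\kappa)(|L|+|L'|+2|S_{11}|)+2\kappa\\
&\ge(2+2\kappa)y+(2-6\kappa)\ph+2\kappa>11.98.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{step}]
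Measure lengths in $\lambda^{-1}\hX$. Propositions \ref{three}, \ref{planar} and \ref{nonplanar} prove (A1)--(A5) when $W$ is the cycle space of a connected bridgeless subgraph. It follows that a disconnected bridgeless subgraph of rank $2$, $3$ or $4$ has length at least $2$, $1+g_2$ or $1+g_3$, respectively. Deleting edges then gives (A1) for all $W$, so Lemma \ref{conseq}(a) applies.

For the remaining subspaces $W$, the graph $\supp W$ is disconnected or has rank greater than $\dim W$. If $\dim W=3$, this gives $|W|\ge\ph^2>f>t$, and (A2) and (A3) follow. If $\dim W=4$, it gives $|W|\ge g_5>\tau/\lambda$, and (A4) and (A5) follow.
\end{proof}

\section{Some applications}

\subsection{Laws for solvable groups}

The number of variables plays no role in Theorem \ref{main}. For $k\ge2$, take a connected cubic graph of rank $k$. Give the edges of a spanning tree length $0$ and all other edges length $1$. Then $|W|\ge\dim W$ for all $W$, so the graph is admissible, and the proof of Corollary \ref{lower} applies to $\F_k$. Thus the shortest non-trivial law of all $n$-step solvable groups, in any number of variables, has length between $\lambda^n$ and $\ph\lambda^n$. Since $\ph<\lambda$, we obtain a quantitative form of residual solvability that is exact to within one step.

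\begin{corollary}
Let $k\ge2$ and $R\ge1$. Let $D(R)$ be the least $n$ such that every non-trivial element of $\F_k$ of length at most $R$ survives in an $n$-step solvable quotient. Then
$$\lfloor\log_{1+\sqrt5}R\rfloor\le D(R)\le\lfloor\log_{1+\sqrt5}R\rfloor+1.$$
\end{corollary}

\subsection{Derived series of normal subgroups}

For a non-trivial normal subgroup $\Lambda\subset\F_2$, let $\girth(\Lambda)$ be the least value of $\ell$ on its non-trivial elements. The tripling theorem of \cite{et} gives $\girth(\Lambda^{(n)})\ge3^n\girth(\Lambda)$. The optimal base in this estimate is again $1+\sqrt5$.

\begin{corollary}
For all $n\ge0$, we have $\girth(\Lambda^{(n)})\ge\frac23(1+\sqrt5)^n\girth(\Lambda)$.
\end{corollary}
\begin{proof}
Rescale the cover of $X_0$ corresponding to $\Lambda$ so that its girth is $3/2$. A space $W$ of cycles of dimension $d$ then has
$$|W|=2^{1-d}\sum_{w\in W}|w|\ge3(1-2^{-d}).$$
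These bounds imply (A1)--(A5). Now apply Theorem \ref{step} $n$ times.
\end{proof}

\begin{thebibliography}{99}

\bibitem{dls} C. Droms, J. Lewin and H. Servatius, \emph{The length of elements in free solvable groups}, Proc. Amer. Math. Soc. \textbf{119} (1993), 27--33.

\bibitem{elk} A. Elkasapy, \emph{A new construction for the shortest non-trivial element in the lower central series}, arXiv:1610.09725.

\bibitem{et} A. Elkasapy and A. Thom, \emph{On the length of the shortest non-trivial element in the derived and the lower central series}, J. Group Theory \textbf{18} (2015), 793--804.

\bibitem{fox} R. H. Fox, \emph{Free differential calculus. I. Derivation in the free group ring}, Ann. of Math. (2) \textbf{57} (1953), 547--560.

\bibitem{fis} J. Friedman, A. Izsak and L. Silberman, \emph{Abelian girth and girth}, arXiv:1511.03678.

\bibitem{gsu} F. Gul, M. Sohrabi and A. Ushakov, \emph{Magnus embedding and algorithmic properties of groups $F/N^{(d)}$}, arXiv:1501.01001.

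\bibitem{keren} D. Keren, \emph{A unipotent witness: vanishing orders of word maps on $\mathrm{SU}(2)$ and lengths in the lower central series}, arXiv:2611.28382.

\bibitem{levi} F. Levi, \emph{\"Uber die Untergruppen der freien Gruppen II}, Math. Z. \textbf{37} (1933), 90--97.

\bibitem{mp} J. Malestein and A. Putman, \emph{On the self-intersections of curves deep in the lower central series of a surface group}, Geom. Dedicata \textbf{149} (2010), 73--84.

\bibitem{mruv} A. Myasnikov, V. Roman'kov, A. Ushakov and A. Vershik, \emph{The word and geodesic problems in free solvable groups}, Trans. Amer. Math. Soc. \textbf{362} (2010), 4655--4682.

\bibitem{wei} V. K. Wei, \emph{Generalized Hamming weights for linear codes}, IEEE Trans. Inform. Theory \textbf{37} (1991), 1412--1418.

\end{thebibliography}

\end{document}
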